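\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rr}{\mathsf{r}}
\newcommand{\tf}{\mathfrak{t}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Int}{Int}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Claim}[equation]{Claim}
\newtheorem{Question}[equation]{Question}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\numberwithin{equation}{section}

\title[Elliptic regularization of the Ricci flow]{Elliptic regularization of the Ricci flow and expanding solitons asymptotic to thin cones}
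\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct 4-dimensional gradient expanding solitons asymptotic to cones whose link metric satisfies no curvature condition. For every metric $h$ on $S^3/\Gamma$ and all small $\eps>0$, the cone $dr^2+\eps^2r^2h$ is the asymptotic cone of such a soliton on $\IR^4/\Gamma$.

We also identify the limit $\eps\to0$. After passing to the cover $\IR^4$, the level sets of the potential converge to the 3-dimensional Ricci flow through singularities that starts from $h$, up to its extinction time. So this flow is a limit of smooth, complete solutions of an elliptic equation, as in Ilmanen's construction for mean curvature flow.

Finally, we find a cone of positive scalar curvature over $\RP^2\times S^1$ that is not the asymptotic cone of any gradient expanding soliton with isolated singularities. This answers a question of Bamler and Chen in the negative for non-orientable links.
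\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and brief summary of the main results}
An expanding soliton that is asymptotic to a cone describes a Ricci flow coming out of that cone. Such solitons are expected to carry 4-dimensional Ricci flows past conical singularities. Bamler and Chen \cite{BC} defined a degree that counts them, and deduced that every cone over $S^3/\Gamma$ with non-negative scalar curvature is the asymptotic cone of a gradient expanding soliton. They left open how the sign of the scalar curvature is related to existence, and asked the following two questions.

\begin{Question}\label{Q_sufficient}
Does every 4-dimensional cone with non-negative scalar curvature admit a gradient expanding soliton with non-negative scalar curvature?
\end{Question}

\begin{Question}\label{Q_necessary}
If the degree is non-zero, does every cone admit a gradient expanding soliton, whatever its scalar curvature?
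\end{Question}

The obstacle in Question~\ref{Q_necessary} is compactness. The argument of \cite{BC} bounds the entropy of a soliton by that of its cone, and the latter is $-\infty$ as soon as Perelman's $\lambda$-invariant of the link is less than $2$.

We overcome this obstacle for \emph{thin cones}
\[ \gamma_{h,\eps}:=dr^2+\eps^2r^2h, \]
where $h$ is arbitrary and $\eps$ is small. If $\lambda[h]\le 0$, then all these cones have entropy $-\infty$. We prove that a soliton asymptotic to $\gamma_{h,\eps}$ must trace out the 3-dimensional Ricci flow of $h$, including its passage through singularities. Compactness then follows from the finite-time extinction of this flow. As a result, every metric on $S^3/\Gamma$, scaled down sufficiently, is the link of a cone with an expanding soliton. Read in the other direction, the result approximates the singular Ricci flow by smooth solitons.

We also show that the answer to Question~\ref{Q_sufficient} is no if non-orientable links are allowed.

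\subsection{Historical context}
Expanding solitons are known to exist for cones with positivity conditions on the curvature \cite{SS,Der,CLP,CLL}, for K\"ahler cones \cite{CDS}, for cones close to Euclidean space \cite{KoL}, and in cohomogeneity one (see \cite{Raj} and its references). See \cite{BCC} for a recent non-K\"ahler example over a K\"ahler cone. Of these results, \cite{BC} is the closest to ours, and we use its deformation theory. Lai \cite{Lai} used degenerating positively curved cones to produce steady solitons.

Ilmanen \cite{Ilm} constructed weak mean curvature flows as limits of translating solitons in one dimension higher. For Ricci flow, Perelman \cite[\S6]{P1} and Cabezas-Rivas and Topping \cite{CRT} showed that the spacetime of a \emph{smooth} flow carries metrics that are \emph{approximately} Ricci flat or approximately solitons. Our time function is that of the canonical expanding soliton of \cite{CRT}. Our solitons, however, are exact and complete, and they follow the flow beyond its singularities. The limiting flow was constructed by Kleiner and Lott \cite{KL}, and its uniqueness is due to Bamler and Kleiner \cite{BK}.

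Our blow-up analysis uses Bamler's theory of non-collapsed limits \cite{B1,B2,B3}. The splitting of the shrinking limits in Lemma~\ref{Lem_models} has a counterpart for steady solitons in \cite{BCDMZ}; see also \cite{CDM}. The proof of Claim~\ref{Cl_pinching} adapts an argument of B.-L.~Chen \cite{Chen}.

\subsection{Statement of the results}\label{subsec_results}
The expander degree $\deg_{\exp}(X)$ of \cite{BC} is defined for compact 4-orbifolds $X$ with isolated singularities that satisfy two conditions. First, $\partial X$ is smooth and admits positive scalar curvature. Second, $X$ is covered by a manifold $\hat X$ with $H_2(\hat X;\IZ)=0$ and torsion-free $H_1(\hat X;\IZ)$. We call $X$ \emph{admissible} if, in addition, $\hat X$ can be chosen compact and orientable.

\begin{Theorem}\label{Thm_existence}
Let $X$ be admissible and suppose that $\deg_{\exp}(X)$ is odd. For every smooth Riemannian metric $h$ on $\partial X$ there is an $\eps_0>0$ such that, for all $0<\eps<\eps_0$, there is a gradient expanding soliton on $\Int X$ asymptotic to $\gamma_{h,\eps}$.

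In particular, this holds for $X=D^4/\Gamma$, for every finite $\Gamma\subset SO(4)$ acting freely on $S^3$.
\end{Theorem}

Let $(M,g,f)$ be asymptotic to $\gamma_{h,\eps}$. Set $u:=-f$, normalized such that $u=R+2+|\nabla u|^2$. Away from the critical points of $u$, define a time function, a time vector field and a metric on the time-slices by
\begin{equation}\label{eq_spacetime}
\tf:=\frac1{4\eps^2u},\qquad \partial_\tf:=\frac{\nabla\tf}{|\nabla\tf|^2},\qquad k:=\tf\,g|_{\ker d\tf}.
\end{equation}
In the next theorem, $\rr$ denotes the curvature scale of the Ricci flow associated with the soliton (see Subsection~\ref{subsec_identities}).

\begin{Theorem}\label{Thm_convergence}
Let $N$ be a closed 3-manifold, let $h_i\to h$ smoothly on $N$, and let $\eps_i\to0$. Let $(M_i,g_i,f_i)$ be gradient expanding solitons asymptotic to $\gamma_{h_i,\eps_i}$, where the $M_i$ are orientable manifolds with $H_2(M_i;\IZ_2)=0$. Let $\MM$ be the singular Ricci flow starting from $(N,h)$, and let $T(h)\in(0,\infty]$ be its extinction time.

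Then there are time-preserving embeddings $\Phi_i:\mathcal U_i\to M_i$, defined on open subsets that exhaust $\MM_{>0}$, with the following properties.
\begin{enumerate}[label=(\alph*)]
\item $\Phi_i^*\partial_{\tf_i}$ and $\Phi_i^*k_i$ converge locally smoothly to the time vector field and the metric of $\MM$.
\item For every $c>0$ there is a compact subset of $\MM_{>0}$ whose image contains, for large $i$, all points with $\tf_i\le c^{-1}$ and $\sqrt{\tf_i}\,\rr(\cdot,1)\ge c$.
\item $\max_{M_i}\tf_i\to T(h)$.
\end{enumerate}
\end{Theorem}

Combining the two theorems gives:

\begin{Corollary}
Every singular Ricci flow starting from a metric on $S^3$ is a limit, in the sense of Theorem~\ref{Thm_convergence}, of smooth, complete gradient expanding solitons on $\IR^4$.
\end{Corollary}

Our last result concerns Question~\ref{Q_sufficient}. Let $g_{\RP^2}$ have curvature $1$. The cone over the metric $h_L:=\frac14g_{\RP^2}+L^2d\theta^2$ on $\RP^2\times S^1$ has scalar curvature $2r^{-2}>0$.

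\begin{Theorem}\label{Thm_nonexistence}
If $L$ is large, then no gradient expanding soliton on any 4-orbifold with isolated singularities is asymptotic to $dr^2+r^2h_L$.
\end{Theorem}

Note that the link bounds $\RP^2\times D^2$, so its cobordism class is not the obstruction.

We stress two limitations. Theorem~\ref{Thm_existence} does not settle Question~\ref{Q_necessary}, since $\eps_0$ depends on $h$. Moreover, our proof uses Perelman's extinction theorem, so it is not an independent construction of singular Ricci flows.

\subsection{Open questions}
The main remaining question is whether Theorem~\ref{Thm_existence} holds for all $\eps>0$. One may also ask whether the soliton is unique for small $\eps$, as the uniqueness of its limit suggests. Lastly, an analog of Theorem~\ref{Thm_existence} in dimension 5 would suggest a route to 4-dimensional Ricci flows through singularities.

\subsection{Overview of the proof}
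The Ricci flow associated with a soliton carries a 1-Lipschitz function $\rho$ whose square solves the heat equation. At time $0$ it is the radial coordinate of the cone. Near the level $\rho=\eps^{-1}$ the flow starts out close to $\IR\times(N,h)$.

In Section~\ref{sec_thin} we show that conjugate heat kernels based at this level stay near it. They do not see the tip of the cone, and this gives an entropy bound. We also show that $\rho$ splits off a line at all scales much larger than $\eps$.

At scale $\eps$ and below, the geometry is 4-dimensional and we do not classify it. No lower bound on the sectional curvature is available either. The key step, in Section~\ref{sec_canonical}, is to show that these regions nevertheless never enter a blow-up at a larger scale, and that every such blow-up is a line times a $\kappa$-solution.

In Section~\ref{sec_convergence} we pass to the limit and apply the uniqueness theorem of \cite{BK}. In Section~\ref{sec_main} we deduce that $u$ is bounded from below, which gives compactness and Theorem~\ref{Thm_existence}. Section~\ref{sec_counter} proves Theorem~\ref{Thm_nonexistence} and only uses Subsections~\ref{subsec_conventions} and \ref{subsec_identities}.

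\section{Preliminaries}

\subsection{Conventions}\label{subsec_conventions}
We follow \cite{BC}. A gradient expanding soliton is a complete Riemannian 4-orbifold $(M,g)$ with isolated singularities, together with a function $f$ such that $\Ric+\nabla^2f+\frac12g=0$. It is asymptotic to a smooth cone $\gamma$ over a closed manifold $N$ if there is an embedding $\iota:\IR_+\times N\to M$ such that each $M\setminus\iota((r,\infty)\times N)$ is compact and
\begin{equation}\label{eq_asymptotics}
\iota^*\nabla f=-\tfrac12r\partial_r,\qquad |\nabla^m(\iota^*g-\gamma)|\le C_mr^{-2-m}\quad\text{for } r\ge R_0,\ m\ge0.
\end{equation}
By \cite[\S2.4]{BC}, the constants $R_0,C_m$ depend only on bounds for the curvature of the link, its derivatives and the injectivity radius. The same holds for the bound $|u\circ\iota-\frac14r^2|\le C$ on $\{r\ge R_0\}$. By \cite[\S2.3]{BC} we have $R>-2$, and $R>0$ if $R_\gamma>0$.

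We write $\triangle_f=\triangle-\nabla_{\nabla f}$ and $\square=\partial_t-\triangle$. The symbol $o(1)$ refers to $i\to\infty$.

\subsection{Basic identities}\label{subsec_identities}
With the normalization of Subsection~\ref{subsec_results},
\begin{equation}\label{eq_u}
\nabla^2u=\Ric+\tfrac12g,\qquad \triangle u=R+2>0,\qquad \triangle_fu=u>0.
\end{equation}
The associated Ricci flow is $g_t=t\phi_t^*g$, $t>0$, where $\phi_t$ is the flow of $t^{-1}\nabla f$ with $\phi_1=\mathrm{id}$. It satisfies $R>-2/t$, and $\iota^*g_t\to\gamma$ locally smoothly as $t\to0$. Define
\[ \rho(x,t):=2\sqrt{t\,u(\phi_t(x))}. \]
Then $\rho(\iota(r,z),t)\to r$ as $t\to0$. From \eqref{eq_u} we get $\square\rho^2=0$ and
\begin{equation}\label{eq_rho}
\begin{gathered}
|\nabla\rho|^2=1-\frac{4t(tR+2)}{\rho^2},\qquad \rho\,\partial_t\rho=2(tR+2),\\
\rho\,\nabla^2\rho=2t\Ric+g_t-d\rho\otimes d\rho.
\end{gathered}
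\end{equation}
In particular $|\nabla\rho|\le1$, $\partial_t\rho\ge0$ and $\triangle\rho^2\ge0$.

The \emph{curvature scale} $\rr(x,t)$ is the supremum of all $a\le\frac12\sqrt t$ such that $|\Rm|\le a^{-2}$ on $B(x,t,a)\times[t-a^2,t]$. The orbits of $(\phi_\lambda)$ are the gradient lines of $\rho(\cdot,t)$. Self-similarity gives
\begin{equation}\label{eq_selfsimilar}
\rho(\phi_\lambda(x),t)=\lambda^{-1/2}\rho(x,\lambda t),\qquad \rr(\phi_\lambda(x),t)=\lambda^{-1/2}\rr(x,\lambda t).
\end{equation}

\subsection{Heat kernel and entropy estimates}
Consider a Ricci flow on a 4-manifold that is complete and has bounded curvature on compact time-intervals. The results of \cite{B1,B2,B3} hold in this setting by \cite[Appendix A]{B4}.

Let $\nu_{x,t;s}$ be the conjugate heat kernel measure based at $(x,t)$. Let $\NN_{x,t}(\tau)\le0$ be the pointed Nash entropy, which is scale invariant and non-increasing in $\tau$. Put $\Var_s(\mu,\mu')=\iint d_s^2\,d\mu\,d\mu'$. We use the following facts, in which $H$ and $\delta_0$ are universal constants.

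\begin{enumerate}[label=(H\arabic*)]
\item\label{H_var} \cite[\S3]{B1} $\sqrt{\Var_s}$ satisfies the triangle inequality and dominates the Wasserstein distance $d_{W_1}$. The function $s\mapsto\Var_s(\nu_{x_1,t_1;s},\nu_{x_2,t_2;s})+Hs$ is non-decreasing. For $s<t$, every $(x,t)$ has a \emph{center} $(z,s)$, that is, a point with $\Var_s(\delta_z,\nu_{x,t;s})\le H(t-s)$.
\item\label{H_R} \cite[Proposition 5.13]{B1} $\int R\,d\nu_{x,t;s}\le 2/(t-s)$.
\item\label{H_change} \cite[Corollary 5.11]{B1} If $R\ge-K$ from time $s$ on, $K\geq 0$, and $s<t^*\le t_1,t_2$, then $\NN_{x_1,t_1}(t_1-s)-\NN_{x_2,t_2}(t_2-s)$ is at most
\[ \Big(\frac2{t^*-s}+K\Big)^{1/2}d_{W_1}(\nu_{x_1,t_1;t^*},\nu_{x_2,t_2;t^*})+2\log\frac{t_2-s}{t^*-s}. \]
\item\label{H_vol} \cite[Theorems 6.1, 8.1]{B1} $|B(x,t,a)|\le Ce^{\NN_{x,t}(a^2)}a^4$, where $C$ depends on a lower bound for $a^2R$. If $R\le a^{-2}$ on this ball, then $|B(x,t,a)|\ge ce^{\NN_{x,t}(a^2)}a^4$.
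\item\label{H_eps} \cite[Theorem 10.2]{B1} If $\NN_{x,t}(a^2)\ge-\delta_0$, then $|\Rm|\le(\delta_0a)^{-2}$ on $B(x,t,\delta_0a)\times[t-(\delta_0a)^2,t]$.
\item\label{H_worldline} \cite[Proposition 9.5]{B1} If $|\Rm|\le Ka^{-2}$ on $B(x,t,a)\times[t-a^2,t]$, then $\Var_s(\delta_x,\nu_{x,t;s})\le C(K)a^2$ for $s\in[t-a^2,t]$.
\item\label{H_soliton} \cite[Theorems 2.5, 2.10, 2.18, 2.46]{B3} Consider a sequence of such flows on intervals exhausting $(-\infty,0]$, with $\NN_{x_i,0}(\tau)\to W>-\infty$ for every $\tau>0$. Then a subsequence converges to a gradient shrinking soliton of entropy $W$ on a complete orbifold with isolated singularities. On the regular part, the flows and the conjugate heat kernels converge smoothly.
\end{enumerate}

On a soliton we have $\rho^2(x,t)=\int\rho^2\,d\nu_{x,t;s}$. Since $\rho$ is 1-Lipschitz, the triangle inequality in $L^2(\nu_{x,t;s})$ gives
\begin{equation}\label{eq_rho_center}
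|\rho(q,s)-\rho(x,t)|^2\le\Var_s(\delta_q,\nu_{x,t;s})\qquad\text{for all } q.
\end{equation}

We also use pseudolocality \cite[\S10]{P1}, \cite{Lu}. If $|\Rm|\le a^{-2}$ on $B(x,t,a)$ and this ball has volume at least $va^4$, then $|\Rm|\le(ca)^{-2}$ on $B(x,t,ca)\times[t,t+(ca)^2]$, where $c=c(v)$. Together with Shi's estimates and the uniqueness theorem of \cite{CZ}, it has the following standard consequence.

\begin{enumerate}[label=(P)]
\item\label{P_persist} Suppose that the pointed time-$t_i$ slices of a sequence of flows converge smoothly to $\IR\times(Z,k)$, with $Z$ closed and $t_i\to t_\infty$. Then the flows converge smoothly to $\IR\times(Z,k_t)$, uniformly up to the initial time, for as long as the Ricci flow $k_t$ with $k_{t_\infty}=k$ is smooth.
\end{enumerate}

\subsection{Singular Ricci flows}\label{subsec_singular}
A Ricci flow spacetime is a 4-manifold with a time function $\tf$, a vector field $\partial_\tf$ with $\partial_\tf\tf=1$, and a metric $k$ on $\ker d\tf$ with $\mathcal L_{\partial_\tf}k=-2\Ric_k$. A $\kappa$-solution is a complete, non-flat ancient 3-dimensional Ricci flow with bounded non-negative sectional curvature that is $\kappa$-noncollapsed at all scales.

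There is a universal $\eps_{\mathrm{can}}>0$ with the following property \cite[Theorem 1.3, Corollary 1.4]{BK}. Suppose that a spacetime has a closed orientable initial slice $(N,h)$, and that for every $T<\infty$:
\begin{enumerate}[label=(\roman*)]
\item the sets $\{\tf\le T,\ |\Rm|\le C\}$ are compact;
\item at every point of $\{\tf\le T\}$ with sufficiently large curvature, the rescaled time-slice is $\eps_{\mathrm{can}}$-close to the final slice of a $\kappa$-solution.
\end{enumerate}
Then the spacetime is isometric to the singular Ricci flow $\MM$ of \cite{KL} starting from $(N,h)$. Here (i) implies the $0$-completeness assumed in \cite{BK}.

We set $T(h):=\sup\{t:\MM_t\ne\emptyset\}$. If $N$ admits positive scalar curvature, then $T(h)<\infty$ for every $h$. Indeed, $\MM$ is a limit of Ricci flows with surgery \cite{KL}, and their extinction times are bounded independently of the surgery scale \cite{P3,CM}.

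\section{Solitons asymptotic to thin cones}\label{sec_thin}
In Sections~\ref{sec_thin}--\ref{sec_convergence} we work in the setting of Theorem~\ref{Thm_convergence}. Let $g_{i,t}$ be the associated flows and put
\[ y_i:=\rho_i-\eps_i^{-1}. \]
Fix $t_0>0$ such that the Ricci flow $h_t$ starting from $h$ is smooth on $[0,t_0]$. Fix also $T>t_0$. Constants may depend on $h$ and $T$.

\subsection{Non-collapsing}

\begin{Lemma}\label{Lem_early}
In the coordinates $(\sigma,z)\mapsto\iota_i(\eps_i^{-1}+\sigma,z)$ we have $g_{i,t}\to d\sigma^2+h_t$ and $y_i\to\sigma$, locally smoothly on $\IR\times N$ and uniformly for $t\in(0,t_0]$. For every $A$ and large $i$, the sets $\{|y_i(\cdot,t)|\le A\}$, $t\le t_0$, lie in $\{|\sigma|\le A+1\}$.
\end{Lemma}

\begin{proof}
In these coordinates the cones are $d\sigma^2+(1+\eps_i\sigma)^2h_i$, which converge to $d\sigma^2+h$. Choose $t_i\to0$ so fast that $g_{i,t}\to d\sigma^2+h$ uniformly for $t\le t_i$, and apply \ref{P_persist}. The convergence of $y_i$ follows from \eqref{eq_rho}.

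Since $\partial_t\rho\ge0$, we have $y_i\ge\sigma$. The complement of $\{\sigma>-A-1\}$ in $M_i$ is compact and $\rho^2$ is subharmonic. So $y_i\le-A-1+o(1)$ on this complement.
\end{proof}

\begin{Lemma}\label{Lem_entropy}
There is a $Y<\infty$ such that, for large $i$, we have $\NN_{x,t}(t/2)\ge-Y$ whenever $|y_i(x,t)|\le1$ and $0<t\le T$.
\end{Lemma}

\begin{proof}
For $t\le t_0$ this follows from Lemma~\ref{Lem_early} and the upper volume bound in \ref{H_vol}. In this range it even holds on $\{|y_i|\le A\}$, for any fixed $A$.

For $t>t_0$ let $(z,t_0)$ be a center of $(x,t)$. By \eqref{eq_rho_center} we have $|y_i(z,t_0)|\le1+\sqrt{HT}$. Now \ref{H_change}, with $s=t_0/2$ and $t^*=t_0$, gives
\[ \NN_{x,t}(t/2)\ge\NN_{x,t}(t-t_0/2)\ge\NN_{z,t_0}(t_0/2)-C. \qedhere \]
\end{proof}

\subsection{Splitting above the scale $\eps$}

\begin{Lemma}\label{Lem_splitting}
There is a $c>0$ with the following property. Suppose that $|y_i(x_i,t_i)|\le1$, $t_i\le T$ and $\rr(x_i,t_i)\ge a_i$, where $a_i/\eps_i\to\infty$. Then:
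\begin{enumerate}[label=(\alph*)]
\item For large $i$, $\rr\ge ca_i$ on $B(x_i,t_i,ca_i)\times[t_i-(ca_i)^2,t_i+(ca_i)^2]$.
\item After parabolic rescaling by $a_i^{-1}$, the flows on these sets subconverge smoothly. The functions $a_i^{-1}(y_i-y_i(x_i,t_i))$ converge to a time-independent function whose gradient is parallel and has unit length.
\item For every $A$ and large $i$, the gradient line of $\rho(\cdot,t_i)$ through $x_i$ contains a segment on which $\rr\ge ca_i/2$ and on which $\rho$ takes all values within $Aa_i$ of $\rho(x_i,t_i)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Assertion (a) and the subconvergence follow from Lemma~\ref{Lem_entropy}, \ref{H_vol} and pseudolocality. On these sets \eqref{eq_rho} gives
\[ \big(1-|\nabla\rho|^2\big)+a_i|\nabla^2\rho|+a_i|\partial_t\rho|\le C\eps_i/a_i\to0, \]
which proves (b).

For (c), consider the points $\phi_\lambda(x_i)$ with $|\lambda-1|\,t_i\le(ca_i)^2$. By (a) and \eqref{eq_selfsimilar}, they satisfy $\rr(\cdot,t_i)\ge ca_i/2$. By (b), $\rho(x_i,\lambda t_i)$ varies by $o(a_i)$. So by \eqref{eq_selfsimilar}, $\rho(\phi_\lambda(x_i),t_i)$ varies in both directions by at least $c'a_i^2/\eps_i-o(a_i)$. This is much larger than $a_i$.
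\end{proof}

\subsection{Almost self-similar points}
The \emph{models} are the static flow on $\IR^4$ and the round shrinking flows on $\IR^2\times S^2$ and $\IR\times S^3/\Gamma$ that become extinct at time $0$. We call them flat, cylindrical and spherical. Their entropies are
\[ 0,\qquad \log(2/e),\qquad \log\big(2\sqrt\pi e^{-3/2}/|\Gamma|\big). \]
These numbers form a discrete set, and each of them determines the type of the model. At time $-1$ the cylindrical model has $R=1$ and the spherical models have $R=\frac32$.

\begin{Definition}
A point $(x,t)$ is \emph{$\delta$-close to a model at scale $a$} if two conditions hold. First, $\NN_{x,t}(a^2)$ is within $\delta$ of the entropy of the model. Second, for every center $(z,t-a^2)$, the flow on $B(z,t-a^2,a/\delta)\times[t-a^2/\delta,t-\delta a^2]$ is $\delta$-close in $C^{[1/\delta]}$ to the model, after shifting $t$ to $0$ and rescaling by $a^{-1}$.
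\end{Definition}

By \ref{H_eps}, the model is not flat if $\delta\le\delta_0$ and $\rr(x,t)<\delta_0a\le\frac12\sqrt t$.

\begin{Lemma}\label{Lem_models}
For every $\delta>0$ there are $\eta>0$ and $\Lambda_0<\infty$ such that the following holds for large $i$. Let $|y_i(x,t)|\le\frac12$ and $t_0/2\le t\le T$.
\begin{enumerate}[label=(\alph*)]
\item If $a\in[\eps_i/\eta,\eta]$ and $\NN_{x,t}(\eta a^2)-\NN_{x,t}(a^2/\eta)\le\eta$, then $(x,t)$ is $\delta$-close to a model at scale $a$.
\item Every interval $[b,\Lambda_0b]\subset[\eps_i/\eta,\eta]$ contains a scale at which $(x,t)$ is $\delta$-close to a model.
\end{enumerate}
\end{Lemma}

\begin{proof}
Take counterexamples to (a) with $\eta\to0$ and $i\to\infty$, and rescale by $a^{-1}$. By Lemma~\ref{Lem_entropy} and \ref{H_soliton}, they subconverge to a shrinking orbifold soliton. The limiting heat kernel is positive, so compact subsets of the regular part stay at bounded distance from the centers. By \eqref{eq_rho_center}, Lemma~\ref{Lem_splitting}(b) applies there. Hence the regular part carries a parallel unit gradient field.

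The local group of an isolated singular point fixes no vector. So the limit is smooth and splits as $\IR\times Z$, where $Z$ is a complete 3-dimensional shrinking soliton. By the classification of these \cite{CCZ}, $Z$ is $\IR^3$, $S^3/\Gamma$, $\IR\times S^2$, or a $\IZ_2$-quotient of $\IR\times S^2$.

In the last case, $M_i$ contains an embedded $\RP^2$ with a nowhere vanishing normal field. However, a surface $F$ that is null-homologous modulo $2$ in an oriented 4-manifold has normal Euler number $2\chi(F)$ modulo $4$, by Whitney's congruence \cite{Yam}. So this case does not occur. The limit is therefore a model, and this proves (a).

Assertion (b) follows from (a) by the pigeonhole principle, since $\NN_{x,t}$ is monotone and takes values in $[-Y,0]$ on $(0,t/2]$.
\end{proof}

Closeness to a spherical model propagates far beyond the ball in the definition.

\begin{Lemma}\label{Lem_long_neck}
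There is a $\delta_1>0$ with the following property. Let $(x_i,t_i)$ be points as in Lemma~\ref{Lem_models} that are $\delta_1$-close to a spherical model at scales $a_i\to0$, where $a_i/\eps_i\to\infty$. Rescale the slices at time $t_i-a_i^2$ by $a_i^{-1}$ and base them at centers. Then they subconverge smoothly to $\IR\times Z$, where $Z$ is closed, $\Ric_Z>0$ and $R_Z>1$.
\end{Lemma}

\begin{proof}
Near the centers, $\nabla\rho$ is asymptotically parallel by Lemma~\ref{Lem_splitting}(b). So it is close to the only Ricci-null direction of the model. The component $Z_i$ of the level set of $\rho$ through the center is therefore closed and almost round.

By Lemma~\ref{Lem_splitting}(c), the gradient lines through $Z_i$ have curvature scale at least $c'a_i$ along segments of length $A_ia_i$ in both directions, for some $A_i\to\infty$. By Lemma~\ref{Lem_splitting}(b), the union of these segments subconverges to a product.
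\end{proof}

\section{Canonical neighborhoods}\label{sec_canonical}

\subsection{Statement of the main result}

\begin{Proposition}\label{Prop_canonical}
Suppose that $y_i(x_i,t_i)=0$ and $t_0\le t_i\le T-1$. Suppose also that $s_i:=\rr(x_i,t_i)$ satisfies $s_i\to0$ and $s_i/\eps_i\to\infty$. Base the flows at $(x_i,t_i)$ and rescale them by $s_i^{-1}$. Then they subconverge smoothly on $(-\infty,0]$ to the product of $\IR$ with a $\kappa$-solution, and $y_i/s_i$ converges to the coordinate on $\IR$.
\end{Proposition}

\subsection{Setup}
For the rest of this section we shift time and rescale, so that $t_i=0$ and $\rr(x_i,0)=1$. Then $R\ge-o(1)$ on bounded time-intervals.

Let $\theta:=c^2$, with $c$ from Lemma~\ref{Lem_splitting}, so that $\rr(x_i,\theta)\ge c$. Define
\begin{gather*}
\mu_{i,t}:=\nu_{x_i,\theta;t},\qquad \Psi_i(q,t):=\Var_t(\delta_q,\mu_{i,t}),\\
Q_i(A,D):=\{(q,t):-D\le t\le0,\ \Psi_i(q,t)\le A^2\}.
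\end{gather*}
The function $\sqrt{\Psi_i}$ is 1-Lipschitz in space. By \ref{H_var}, for $s<t$,
\begin{equation}\label{eq_super}
\int\Psi_i(\cdot,s)\,d\nu_{q,t;s}\le\Psi_i(q,t)+H(t-s).
\end{equation}
So every center $(z,s)$ of a point $(q,t)\in Q_i(A,D)$ satisfies
\begin{equation}\label{eq_center_Q}
\sqrt{\Psi_i(z,s)}\le A+2\sqrt{H(t-s)}.
\end{equation}
Similarly, \ref{H_worldline} gives
\begin{equation}\label{eq_worldline_Q}
\sqrt{\Psi_i(q,s)}\le\sqrt{\Psi_i(q,t)}+Ca\qquad\text{if } \rr(q,t)\ge a,\ s\in[t-a^2,t].
\end{equation}
In particular, $\Psi_i(x_i,0)$ is bounded. By \eqref{eq_rho_center}, the rescaled function $y_i$ is bounded on $Q_i(A,D)$. So for large $i$ the lemmas of Section~\ref{sec_thin} apply to the points of this set, at any fixed scale.

The reason for basing $\mu_{i,t}$ at the later time $\theta$ is the following bound. If $s\le0$ and $\Psi_i(z,s)\le A^2$, then $\mu_{i,s}(B(z,s,2A))\ge\frac34$. Also $\int R\,d\mu_{i,s}\le2/\theta$ by \ref{H_R}. Hence, for large $i$,
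\begin{equation}\label{eq_no_thin}
\inf_{B(z,s,2A)}R<3/\theta .
\end{equation}

Pass to a subsequence such that $\lim_i\NN_{x_i,\theta}(L^2)$ exists for all integers $L$. Let $W\in[-Y,0]$ be the limit of these numbers as $L\to\infty$. Applying \ref{H_change} with $t^*=-D$, we get for all $A,D$
\begin{equation}\label{eq_W}
\lim_{L\to\infty}\ \limsup_{i\to\infty}\ \sup_{(q,t)\in Q_i(A,D)}|\NN_{q,t}(L^2)-W|=0.
\end{equation}
By Lemma~\ref{Lem_models}(a), $W$ is the entropy of a model. Moreover, $(x_i,0)$ is arbitrarily close to such a model at scale $L$ if first $L$ and then $i$ is large. The model is not flat, since $\rr(x_i,0)=1$.

We will show that, for a subsequence, there are constants $c_D>0$ with
\begin{equation}\label{eq_goal}
\liminf_{i\to\infty}\ \inf_{Q_i(A,D)}\rr\ \ge\ c_D\qquad\text{for all } A,D.
\end{equation}

\subsection{The spherical case}
Suppose that $W$ is the entropy of a spherical model. Given $D$, fix a large $L$ with $L^2>D+1$. By Lemma~\ref{Lem_long_neck} and \ref{P_persist}, the flows based at centers of $(x_i,0)$ at time $-L^2$ subconverge to $\IR\times(Z,k_t)$ for $t\in[-L^2,t_*)$. Here $Z$ is closed and $\Ric>0$. By Hamilton's theorem \cite{Ham}, $\min R(k_t)\to\infty$ as $t\to t_*$.

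Let $\sigma$ be the coordinate on $\IR$. Let $\chi$ be a cutoff function of $\sigma$ that equals $1$ on $\{|\sigma|\le B\}$, is supported in $\{|\sigma|\le2B\}$, and satisfies $|\chi''|\le C/B^2$. At time $-L^2$, \eqref{eq_center_Q} gives $\int\chi\,d\mu_{i,t}\ge1-C(L)/B^2$. Moreover,
\[ \frac d{dt}\int\chi\,d\mu_{i,t}=\int\square\chi\,d\mu_{i,t}\ge-C/B^2-o(1). \]
So for a suitable $B$, and uniformly on compact subintervals of $[-L^2,\min\{t_*,\theta\})$, we have $\mu_{i,t}(\{|\sigma|\le2B\})\ge\frac34$ for large $i$.

Now \ref{H_R} gives $\frac34\min R(k_t)\le2/(\theta-t)$, and therefore $t_*\ge\theta$. Every point of $Q_i(A,D)$ lies within distance $2A$ of $\{|\sigma|\le2B\}$. So \eqref{eq_goal} holds for this $D$, with $c_D$ determined by the curvature of $k_t$ on $[-L^2,0]$. A diagonal argument gives \eqref{eq_goal} for all $D$.

\subsection{The cylindrical case}
Suppose now that $W=\log(2/e)$. Put $b_0:=\sqrt\theta/2$.

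\begin{Claim}\label{Cl_necks}
For every small $\delta>0$ there is a $\Lambda<\infty$ such that the following holds for all $A,D$, all $0<b\le b_0$ and large $i$. If $(q,t)\in Q_i(A,D)$ and $\rr(q,t)\le b/\Lambda$, then $(q,t)$ is $\delta$-close to the cylindrical model at every scale in $[b,1]$.
\end{Claim}

\begin{proof}
Let $\eta\le\delta$ be as in Lemma~\ref{Lem_models} for $\delta$. Apply Assertion (b) of that lemma with $\delta':=\min\{\delta_0,\delta_1,\eta/2\}$ in place of $\delta$. We get a scale $a'\in[\sqrt\eta\,b/\Lambda_0,\sqrt\eta\,b]$ at which $(q,t)$ is $\delta'$-close to a model. This model is not flat if $\Lambda>\Lambda_0/(\delta_0\sqrt\eta)$.

Suppose that the model were spherical for infinitely many $i$. By Lemma~\ref{Lem_long_neck}, we would have $R\ge(a')^{-2}\ge4/\theta$ on arbitrarily large balls around a center. This contradicts \eqref{eq_center_Q} and \eqref{eq_no_thin}.

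So the model is cylindrical, and $\NN_{q,t}(\eta b^2)\le W+\eta/2$. By \eqref{eq_W} and monotonicity, $\NN_{q,t}(1/\eta)\ge W-\eta/2$ for large $i$. Thus Lemma~\ref{Lem_models}(a) applies at every scale in $[b,1]$. The entropy of the resulting model is within $2\delta$ of $W$, so it is cylindrical.
\end{proof}

\begin{Claim}\label{Cl_bounded}
For all $A,D$ we have $\liminf_i\inf_{Q_i(A,D)}\rr>0$.
\end{Claim}

\begin{proof}
Otherwise we find points in $Q_i(A,D)$ with $\rr\to0$. By Claim~\ref{Cl_necks}, they converge to the cylindrical model at scale $b_0$. So $R\to4/\theta$ on arbitrarily large balls around their centers. This again contradicts \eqref{eq_center_Q} and \eqref{eq_no_thin}.
\end{proof}

So Lemma~\ref{Lem_splitting} applies on $Q_i(A,D)$. It remains to make the bound independent of $A$, and for this we need a sign on the curvature. Let $n\ge0$ be the negative part of the least eigenvalue of the curvature operator, normalized such that its trace is $R$.

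\begin{Claim}\label{Cl_pinching}
For all $A,D$ we have $\sup_{Q_i(A,D)}n\to0$.
\end{Claim}

\begin{proof}
We show by induction on $m\ge0$ that $mn-R\le o(1)$ on every $Q_i(A,D)$. This suffices, since $R$ is bounded on each of these sets. The case $m=0$ is clear.

Let $m\ge1$ and $w:=mn-R$. Fix $B,D$, put $K:=2H+24$, and define on $\{\Psi_i<B,\ -D<t\le0\}$
\[ F:=\frac1{t+D}+G(\Psi_i),\qquad G(x):=\frac{KB}{(B-x)^2}. \]
We claim that $w<F$ for large $i$. Letting $B,D\to\infty$ then completes the induction step.

If the claim fails, there is a first point at which $w=F$. There $w\ge1/D$, so $n$ is bounded away from $0$. Let $\omega$ be a unit eigenvector for the eigenvalue $-n$. Extend it by parallel transport in space and by Uhlenbeck's trick in time. Then $\tilde w:=-m\Rm(\omega,\omega)-R\le w$ is smooth and touches $F$ from below.

By \eqref{eq_super} we have $\square\Psi_i\ge-H$ in the viscosity sense, and $|\nabla\Psi_i|^2\le4B$. So at the touching point
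\begin{equation}\label{eq_touch}
\square\tilde w\ge-\frac1{(t+D)^2}-HG'-4BG''\ge-\frac1{(t+D)^2}-G^2\ge-w^2.
\end{equation}

By Claim~\ref{Cl_bounded} and Lemma~\ref{Lem_splitting}(b), the curvature tensors at the touching points subconverge to that of a product of $\IR$ with a 3-manifold. Let $\lambda_1\ge\lambda_2\ge-n$ be the eigenvalues of the latter, and let $S:=\lambda_1+\lambda_2$. In the limit, $w=(m+1)n-S$. The induction hypothesis says that $0<w\le n$, so $S\ge mn$. The evolution equation of the curvature operator gives, in the limit,
\[ -\square\tilde w=m(n^2+\lambda_1\lambda_2)+2|\Ric|^2=S^2-nS+(m+1)n^2+(m-1)\lambda_1\lambda_2. \]
Since $(\lambda_1+n)(\lambda_2+n)\ge0$, we have $\lambda_1\lambda_2\ge-nS-n^2$. Therefore
\[ -\square\tilde w\ge S(S-mn)+2n^2\ge2w^2, \]
which contradicts \eqref{eq_touch}.
\end{proof}

The last ingredient is a version of the volume argument of Calabi and Yau. A $\delta$-neck is a region that is $\delta$-close, after rescaling, to $(-\delta^{-1},\delta^{-1})\times S^2$.

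\begin{Lemma}\label{Lem_volume}
Let $(Z,z)$ be a complete pointed 3-manifold with non-negative sectional curvature. Suppose that $Z$ contains $\delta$-necks, with $\delta$ small, whose centers $p_j$ go to infinity and whose central spheres have area at most $v$. Then $|B(z,1)|\le8v$.
\end{Lemma}

\begin{proof}
The central spheres separate $Z$. Otherwise an infinite cyclic cover of $Z$ would have infinitely many ends, contrary to the splitting theorem.

Pass to a subsequence such that the initial directions of minimizing geodesics from $z$ to $p_j$ converge. Take $j$ large and $l\gg j$. By Toponogov's theorem, minimizing geodesics from $p_j$ to $z$ and to $p_l$ form an angle close to $\pi$. So they leave the neck at $p_j$ through opposite ends. Being minimizing, they do not return to its central sphere $\Sigma$. Hence $\Sigma$ separates $B(z,1)$ from $p_l$.

Every minimizing geodesic from $p_l$ to a point of $B(z,1)$ thus crosses $\Sigma$, after covering at least half of its length. By Bishop's inequality, the polar area element at $p_l$ grows by a factor of at most $4$ after the crossing. Each such geodesic spends length at most $2$ in $B(z,1)$, and the bound follows.
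\end{proof}

\begin{Claim}
The bound \eqref{eq_goal} holds for a subsequence.
\end{Claim}

\begin{proof}
Pass to a subsequence such that $\lim_i\inf_{Q_i(A,D)}\rr$ exists for all integers $A,D$. Suppose that \eqref{eq_goal} fails for some $D$. Then for every $j$ there is an $A_j$ and, for large $i$, a point $(q_{ij},t_{ij})\in Q_i(A_j,D)$ with $\rr\le1/j$.

By Claim~\ref{Cl_bounded} and Lemma~\ref{Lem_splitting}(c), we can slide these points along gradient lines of $\rho$ to the level $y_i=0$. The new points still have $\rr\le C/j$, with $C$ independent of $j$. So we may assume that $y_i(q_{ij},t_{ij})=0$. We may also assume that $t_{ij}\to t_j$ as $i\to\infty$, and that $t_j\to t_*$.

Let $\beta>0$ be small, and put $s:=t_*-\beta$ and $s':=\min\{t_*+\beta,0\}$. Let $(z_i,s')$ be a center of $(x_i,\theta)$. By Claim~\ref{Cl_bounded}, $\rr(z_i,s')$ has a positive lower bound that is independent of $\beta$. So if $\beta$ is small, then \eqref{eq_worldline_Q} shows that $\Psi_i(z_i,\cdot)$ is bounded on $[s,s']$. Moreover, $|B(z_i,s,1)|$ has a positive lower bound that is independent of $\beta$.

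By Claims~\ref{Cl_bounded} and \ref{Cl_pinching}, the time-$s$ slices based at $z_i$ subconverge to $\IR\times Z$, where $Z$ is complete and has non-negative sectional curvature. Let $z\in Z$ be the projection of the basepoint. Then $|B(z,1)|\ge v_0>0$, with $v_0$ independent of $\beta$.

Fix a small $\delta$, take $j$ large, and put $a:=\sqrt{t_{ij}-s}\le\sqrt{2\beta}$. Let $p^m=p^m_{ij}$ be a center of $(q_{ij},t_{ij})$ at time $t^m:=t_{ij}-4^{-m}a^2$. By Claim~\ref{Cl_necks}, there are $m_j\to\infty$ such that, for large $i$, the point $(q_{ij},t_{ij})$ is $\delta$-close to the cylindrical model at all scales $2^{-m}a$ with $0\le m\le m_j$. By \ref{H_var} and \ref{H_worldline}, for $m<m_j$,
\[ d_{t^m}(p^m,p^{m+1})\le C2^{-m}a. \]
By Claim~\ref{Cl_pinching}, bounded distances from $z_i$ increase by at most $o(1)$ during $[s,s']$. Summing over $m$, we obtain for each fixed $j$
\[ d_{t^{m_j}}(z_i,p^{m_j})\le d_s(z_i,p^0)+C+o(1), \]
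with $C$ independent of $j$. Here we used that $d_s(z_i,p^0)$ is bounded in $i$, by \eqref{eq_center_Q}.

The scalar curvature at $(p^{m_j},t^{m_j})$ is at least $\frac12 4^{m_j}a^{-2}$. So Claim~\ref{Cl_bounded} forces $\liminf_id_s(z_i,p^0_{ij})\to\infty$ as $j\to\infty$. By \eqref{eq_rho_center}, the values $y_i(p^0_{ij},s)$ are bounded independently of $j$. Hence the points $p^0_{ij}$ subconverge, as $i\to\infty$, to points of $\IR\times Z$ whose projections $p_j\in Z$ go to infinity.

Each $p_j$ is the center of a neck whose central sphere has area at most $C\beta$. Lemma~\ref{Lem_volume} gives $v_0\le8C\beta$, which is false for small $\beta$.
\end{proof}

\subsection{Proof of Proposition~\ref{Prop_canonical}}
Fix $A$ and $D$. By \eqref{eq_goal}, we can apply \eqref{eq_worldline_Q} with $a=\frac12\min\{c_{D+1},1\}$ a bounded number of times. This shows that $B(x_i,0,A)\times[-D,0]\subset Q_i(A',D)$ for some $A'$ and large $i$. So the curvature on this set is bounded in terms of $D$ alone.

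The flows therefore subconverge to a complete ancient flow with bounded curvature on compact time-intervals. By Lemma~\ref{Lem_splitting}(b), the limit is $\IR\times(Z,k_t)$, and $y_i$ converges to the coordinate on $\IR$.

The factor $(Z,k_t)$ has non-negative sectional curvature by \cite{Chen}, and bounded curvature by Hamilton's Harnack inequality. It is non-collapsed at all scales by Lemma~\ref{Lem_entropy} and \ref{H_vol}. It is not flat, because $\rr(x_i,0)=1$. \qed

\section{Convergence to the singular Ricci flow}\label{sec_convergence}
In this section we prove Theorem~\ref{Thm_convergence}. We return to the original scale.

\subsection{The limit spacetime}
Consider the hypersurface $\HH_i:=\{y_i=0\}\subset M_i\times(0,\infty)$ and its time-slices $N_{i,t}$. The map $(x,t)\mapsto\phi_t(x)$ identifies $\HH_i$ with $M_i$. Under this identification, the objects in \eqref{eq_spacetime} become
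\[ t,\qquad \partial_t-\frac{\partial_t\rho}{|\nabla\rho|^2}\nabla\rho,\qquad g_{i,t}|_{N_{i,t}}, \]
and $\sqrt{\tf}\,\rr(\cdot,1)$ becomes $\rr$. Away from the critical points, equip $\HH_i$ with the metric $k_i+dt^2$ for which $\partial_{\tf_i}$ is orthogonal to the slices. Put
\[ \HH_i^c:=\{t\le c^{-1},\ \rr\ge c\}\subset\HH_i. \]

By Lemma~\ref{Lem_splitting}(a),(b), for every $c>0$ there is a $c'>0$ such that, for large $i$, the $c'$-balls around points of $\HH_i^c$ are relatively compact and lie in $\HH_i^{c'}$. Any sequence of such balls subconverges smoothly to a piece of a 3-dimensional Ricci flow. Moreover, the divergence theorem and \eqref{eq_u} give, at regular levels,
\[ \int_{N_{i,t}}|\nabla\rho|=2\eps_it^2\int_{\{u_i\le(4\eps_i^2t)^{-1}\}}(R+2)\,dg_i. \]
The last integral is non-increasing in $t$. Together with Lemma~\ref{Lem_early}, this bounds the volume of $\HH_i^{c'}$.

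So $\HH_i^c$ is covered by a bounded number of these balls. We patch their limits together and let $c\to0$, as in \cite[\S2]{KL}. For a subsequence, this yields a possibly disconnected Ricci flow spacetime $\MM'$ and embeddings $\Phi_i$ that satisfy Assertions (a) and (b) of the theorem for $\MM'$. By construction, every $p\in\MM'$ satisfies
\[ \underline\rr(p):=\liminf_{i\to\infty}\rr(\Phi_i(p))>0. \]
By Lemma~\ref{Lem_early}, $\MM'$ agrees with $(N,h_t)$ for $0<t\le t_0$. We add $(N,h)$ as its initial slice.

\subsection{Identification of the limit}
Let $p_j\in\MM'$ be a sequence with bounded times that leaves every compact subset. Put $c_j:=\min\{\underline\rr(p_j),1\}/j$. Choose $i_j$ so large that the following conditions hold:
\begin{itemize}
\item $\eps_{i_j}\le c_j$, and $s_j:=\rr(\Phi_{i_j}(p_j))\ge\frac12\underline\rr(p_j)$;
\item $s_j\to0$, which can be arranged by Assertion (b);
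\item $\Phi_{i_j}^{-1}$ is defined on $\HH_{i_j}^{c_j}$ and is $j^{-1}$-close to an isometry in $C^j$ at scale $c_j$.
\end{itemize}
Then $s_j/\eps_{i_j}\to\infty$, so Proposition~\ref{Prop_canonical} applies to the points $\Phi_{i_j}(p_j)$. Their time-slices in $\HH_{i_j}$, rescaled by $s_j^{-1}$, subconverge to the final slice of a $\kappa$-solution. For every $A$, the balls of radius $As_j$ in these slices satisfy $\rr\ge c(A)s_j$. So they lie in $\HH_{i_j}^{c_j}$ for large $j$.

It follows that the rescaled time-slices of $\MM'$ at $p_j$ subconverge to the same limit. A $\kappa$-solution has positive scalar curvature, so $R(p_j)\to\infty$.

This proves both Properties (i) and (ii) of Subsection~\ref{subsec_singular}. Hence $\MM'$ is the singular Ricci flow $\MM$. Since the limit is unique, the whole sequence converges.

\subsection{The extinction time}
Assertion (a) implies that $\liminf_i\max\tf_i\ge T(h)$.

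Conversely, let $T>t_0$ and suppose that $\max\tf_i\ge T$ for infinitely many $i$. Pick $(x_i,T)\in\HH_i$. Fix small numbers $\delta,b>0$. By Lemma~\ref{Lem_models}(b), $(x_i,T)$ is $\delta$-close to a model at some scale $a_i\in[b/\Lambda_0,b]$.

At a center $(z_i,T-a_i^2)$ the curvature scale is then bounded below, and $|y_i|\le\sqrt H\,b$ by \eqref{eq_rho_center}. Lemma~\ref{Lem_splitting}(c) yields a point of $\HH_i^c$ at the same time, with $c>0$ independent of $i$. So $T(h)\ge T-b^2$ by Assertion (b). Letting $b\to0$ proves Assertion (c). \qed

\section{The main argument}\label{sec_main}

\subsection{Properness over thin cones}
Let $X$ be admissible and let $N=\partial X$. Denote by $\mathcal S$ the moduli space, defined in \cite[\S3]{BC}, of expanding solitons on $\Int X$ that are asymptotic to generalized cones of regularity $C^{30}$. Let $\Pi$ be its projection to the space of generalized cones. Let $\mathcal S_{\mathrm{grad}}\subset\mathcal S$ be the subset of gradient solitons. Its elements over smooth cones have smooth representatives.

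Fix a metric $h$ on $N$ and a metric $h^0$ of positive scalar curvature. Put $h^s:=(1-s)h^0+sh$, and consider the line segment of cones
\[ I_\eps:=\{\gamma_{h^s,\eps}:0\le s\le1\}. \]

\begin{Proposition}\label{Prop_proper}
For all sufficiently small $\eps$, the set $\KK_\eps:=\mathcal S_{\mathrm{grad}}\cap\Pi^{-1}(I_\eps)$ is compact.
\end{Proposition}

\begin{proof}
Lift the solitons to $\Int\hat X$. This manifold is orientable, and $H_2(\hat X;\IZ_2)=0$ by the universal coefficient theorem. We first claim that there are $\eps_0,T,Y$ such that, for $\eps<\eps_0$, the lift of every element of $\KK_\eps$ satisfies
\begin{equation}\label{eq_apriori}
u\ge\frac1{4\eps^2T},\qquad \NN_{x,1}(\tfrac12)\ge-Y\quad\text{for all } x.
\end{equation}

Otherwise we find counterexamples with $\eps_i\to0$ and $s_i\to s$ that violate \eqref{eq_apriori} for $T=Y=i$. Since $\partial\hat X$ admits positive scalar curvature, the singular flow of the lift of $h^s$ becomes extinct in finite time. By Theorem~\ref{Thm_convergence}(c), $\max\tf_i$ is bounded. So every point of the soliton corresponds to a point of $\HH_i$ at bounded time. Lemma~\ref{Lem_entropy} and scale invariance then bound the entropy. This contradiction proves \eqref{eq_apriori}.

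Now fix $\eps<\eps_0$; constants may depend on $\eps$. By \eqref{eq_asymptotics}, the geometry is uniformly controlled on $\iota([R_0,\infty)\times N)$. Let $\Omega$ be the closure of the complement of this region. Since $u$ is subharmonic, $u\le C$ on $\Omega$. As $u=R+2+|\nabla u|^2$, this bounds $|R|$ and $|\nabla f|$ there. By \eqref{eq_u},
\[ \int_\Omega ue^u=\int_\Omega\triangle e^u=\int_{\partial\Omega}\partial_\nu e^u\le C. \]
So the first bound in \eqref{eq_apriori} bounds the volume of $\Omega$. The second bound and \ref{H_vol} give $|B(x,a)|\ge ca^4$ for all $x$ and all $a\le1$.

From here the argument of \cite[\S\S4.3--4.4]{BC} applies, as it uses only these bounds. If the curvature were unbounded, a blow-up would be a non-flat Ricci flat ALE space embedded in $\hat X$. The assumptions on the homology of $\hat X$ exclude this. A packing argument bounds the diameter of $\Omega$. So every sequence in $\KK_\eps$ subconverges in the Cheeger--Gromov sense to a gradient soliton, and by \cite[\S3.6]{BC} it subconverges in $\mathcal S$.
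\end{proof}

\subsection{Proof of Theorem~\ref{Thm_existence}}
We recall four facts from \cite[\S10]{BC}. The first two are established in Proposition 10.1 and its proof at every point of $\mathcal S_{\mathrm{grad}}$, with no condition on the scalar curvature.
\begin{enumerate}[label=(D\arabic*)]
\item\label{D_manifold} A neighborhood of $\mathcal S_{\mathrm{grad}}$ in $\mathcal S$ is a $C^1$ Banach manifold, on which $\Pi$ is Fredholm of index $0$.
\item\label{D_gradient} Let $Q$ be a finite-dimensional real-analytic manifold of generalized cones that is transverse to $\Pi$ at $p\in\mathcal S_{\mathrm{grad}}$. Then every point of $\Pi^{-1}(Q)$ that is close to $p$ and lies over a cone belongs to $\mathcal S_{\mathrm{grad}}$.
\item\label{D_local} Let $F:P\to Q$ be a $C^1$ map between manifolds of equal dimension. Let $I\subset Q$ be compact and connected, with $F^{-1}(I)$ compact. Then $F$ has a local degree modulo $2$ at each point of $I$, and this degree is constant on $I$. It vanishes at points with no preimage.
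\item\label{D_degree} Let $\gamma\in Q$ be a cone with $R_\gamma\ge0$, and let $Q$ be as in \ref{D_gradient} at all points of $\mathcal S_{\mathrm{grad}}\cap\Pi^{-1}(\gamma)$. Let $P$ be a small neighborhood of this set in $\Pi^{-1}(Q)$. Then the local degree of $\Pi|_P$ at $\gamma$ is $\deg_{\exp}(X)$ modulo $2$.
\end{enumerate}

Take $\eps$ so small that $\KK_\eps$ is compact and $\gamma_{h^0,\eps}$ has positive scalar curvature. By \ref{D_manifold} and compactness, there is a finite-dimensional affine family $Q\supset I_\eps$ of generalized cones that is transverse to $\Pi$ along $\KK_\eps$.

Let $P$ be a small open neighborhood of $\KK_\eps$ in $\Pi^{-1}(Q)$. It is a manifold of dimension $\dim Q$. By \ref{D_gradient}, we can choose $P$ such that $P\cap\Pi^{-1}(I_\eps)=\KK_\eps$.

By \ref{D_degree}, the local degree of $\Pi|_P$ at $\gamma_{h^0,\eps}$ is odd. By \ref{D_local}, so is the local degree at $\gamma_{h,\eps}$. Hence $\KK_\eps$ contains a point over $\gamma_{h,\eps}$.

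Finally, $D^4/\Gamma$ is admissible, and $\deg_{\exp}(D^4/\Gamma)=1$ by \cite{BC}. \qed

\section{A cone without an expanding soliton}\label{sec_counter}
We prove Theorem~\ref{Thm_nonexistence}. Suppose that $(M,g,f)$ is asymptotic to the cone over $h_L$, where $L\ge1$. We will extend the projection $\RP^2\times S^1\to S^1$ over $M$.

By Subsection~\ref{subsec_conventions} we have $R>0$, and $2Ru\to1$ at infinity. Moreover,
\begin{equation}\label{eq_Ru}
2Ru\le C_0,\qquad\text{with $C_0$ independent of $L$.}
\end{equation}
Indeed, the constants in \eqref{eq_asymptotics} are uniform in $L\ge1$, which gives \eqref{eq_Ru} for $r\ge R_0$. On the remaining compact set, $R\le u\le C$ because $u$ is subharmonic.

Let $\psi_0:M\to\mathbb C$ be a smooth function that equals $e^{\sqrt{-1}\,\theta}$ for large $r$. By \eqref{eq_asymptotics}, $\triangle_f\psi_0$ and its derivatives are $O(r^{-2})$. By the weighted Schauder theory of \cite[\S5.3]{BC}, there is a function $\psi$ with
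\[ \triangle_f\psi=0,\qquad |\psi-\psi_0|+|\nabla(\psi-\psi_0)|=O(r^{-2}). \]
The Bochner formula and the soliton equation give
\[ \triangle_f|\nabla\psi|^2\ge-|\nabla\psi|^2,\qquad \triangle_fR=-R-2|\Ric|^2\le-R-\tfrac12R^2. \]
So $|\nabla\psi|^2/R$ satisfies the maximum principle. It tends to $\delta:=1/(2L^2)$ at infinity, and therefore
\[ \triangle_f|\psi|^2=2|\nabla\psi|^2\le2\delta R. \]
On the other hand, $\triangle_f\log R\le-1-\frac12R$, and $\triangle_f\log u\le1$ by \eqref{eq_u}. It follows that
\[ \triangle_f\big(|\psi|^2+4\delta\log(2Ru)\big)\le0. \]
The function in parentheses tends to $1$ at infinity, so it is at least $1$ everywhere. By \eqref{eq_Ru},
\[ |\psi|^2\ge1-2L^{-2}\log C_0, \]
which is positive if $L$ is large.

Thus $\psi/|\psi|$ maps $M$ to $S^1$. After a homotopy it equals the projection to $S^1$ for large $r$. Choose a regular value that is not the image of any of the finitely many singular points of $M$. Its preimage, truncated at large $r$, is a compact 3-manifold with boundary $\RP^2$. This is impossible, because $\chi(\RP^2)$ is odd. \qed

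\end{document}
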